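\documentclass{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\title{Griffiths groups of hyperelliptic Jacobians of odd genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\A}{{\mathsf A}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator\Griff{Griff}
\DeclareMathOperator\CH{CH}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\PGL{PGL}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}
\maketitle

\begin{abstract}
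We prove that homological and algebraic equivalence differ, even with rational coefficients, on the Jacobian of a very general complex hyperelliptic curve of any odd genus $g\geq 3$. The cycles are explicit: they come from the rational functions of degree $(g+3)/2$ that identify the branch points in pairs. Their Beauville components of index $(g-1)/2$ are not algebraically trivial, although for $g\geq 5$ these components lie in the kernel of the Abel--Jacobi mapping. The case of even genus is left open.
\end{abstract}

\section{Introduction}

For a smooth complex projective variety $X$, let $\Griff^p(X)$ be the group of homologically trivial cycles of codimension $p$ with rational coefficients, taken modulo algebraic equivalence. This note deals with the question whether these groups vanish for the Jacobian $J$ of a very general hyperelliptic curve $C$ of genus $g$. We show that they do not if $g\geq 3$ is odd. As far as we know, the question was open for every $g\geq 4$. For even $g$ we do not answer it.

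The usual source of cycles on a Jacobian gives nothing here. By G.~Ceresa's theorem \cite{ceresa}, a very general curve of genus at least 3 is not algebraically equivalent to its negative in the Jacobian. Higher components of the class of a curve were detected by N.~Fakhruddin \cite{fakh}, A.~Ikeda \cite{ikeda} and C.~Voisin \cite{voisin}. For a hyperelliptic curve all these classes vanish \cite{cvg}, and A.~Beauville's tautological ring is generated by the theta divisor \cite{taut}. A.~Collino's hyperelliptic substitute for the Ceresa cycle \cite{collino} belongs to a higher Chow group. The Griffiths groups of very general abelian threefolds and fivefolds are nonzero \cite{nori,fakh}, but nonvanishing need not survive specialisation to the hyperelliptic locus.

Our plan is the following. When $g$ is odd, there are finitely many pencils of degree $(g+3)/2$ on $\PP^1$ that pair off the branch points of $C$, and each of them gives a 1-cycle on $J$. Over a hypersurface in the moduli space two pencils come together. We show that the class of the cycle has there a singularity of type $t^{3/2}$ which an algebraically trivial cycle cannot have. We rely on

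\begin{itemize}
\item the special subvarieties of Prym varieties, due to G.~Welters \cite{welters} and A.~Beauville \cite{special}, of which our curves are a degenerate case;
\item D.~Lieberman's use of multiplication by an integer to split the Leray spectral sequence of an abelian scheme, see \cite{deligne};
\item infinitesimal invariants of cycles \cite{green,voisin}, and their evaluation on Schiffer variations as in the work of A.~Collino and G.~P.~Pirola \cite{cp}.
\end{itemize}

The idea of looking at the locus where a many-valued family of cycles ramifies goes back to H.~Clemens \cite{clemens} and M.~Nori \cite{nori}, who apply it to Abel--Jacobi invariants. These vanish in our situation, so we need a version for forms of higher degree (theorem \ref{obstruction}).

Section \ref{results} contains the construction of the cycles and all the statements. The proofs occupy sections \ref{proofobs}--\ref{proofmain}.

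\section{Statement of the results and discussion}\label{results}

\subsection{Cycles on hyperelliptic Jacobians}

\subsubsection{The Beauville decomposition}

{\bf Notation.} All Chow groups have rational coefficients. We write $P_d$ for the space of complex polynomials in $z$ of degree at most $d$, and $[l]$ for multiplication by $l$ on an abelian variety or an abelian scheme.

If $A$ is an abelian variety of dimension $g$, then $\CH^p(A)=\bigoplus_{s=p-g}^{p}\CH^p(A)_{(s)}$, where $[l]^*$ acts on $\CH^p(A)_{(s)}$ as $l^{2p-s}$, see \cite{beauville}. The component $Z_{(s)}$ of a cycle $Z$ is obtained by applying a polynomial in $[2]^*$, so the decomposition respects algebraic equivalence. For a cycle on an abelian scheme we define $Z_{(s)}$ by applying a polynomial in $[2]^*$ that takes the value 1 at $2^{2p-s}$ and vanishes at the other numbers $2^i$, $0\leq i\leq 2g$.

\subsubsection{Functions that pair off the branch points}\label{construction}

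Let $k\geq 3$ and $g=2k-3$. Let $C$ be the curve
$$y^2=G(z),\qquad G(z)=\prod_{i=1}^{2g+2}(z-e_i).$$
Set $a_j=e_{2j-1}$ and $b_j=e_{2j}$ for $j=1,\ldots,2k-2$. We call a mapping $f:\PP^1\to\PP^1$ of degree $k$ {\it admissible} if $f(a_j)=f(b_j)$ for all $j$, and the points $f(a_j)$ and the critical values of $f$ together form a set of $4k-4$ points. The coordinate on the target of $f$ will be denoted by $\tau$.

Given such an $f$, consider the $k$-tuples $((z_1,y_1),\ldots,(z_k,y_k))\in C^k$ such that $z_1,\ldots,z_k$ are the $k$ distinct points of a fibre of $f$. Let $\Sigma$ be the normalisation of the closure of this set. It is a ramified covering of the $\tau$-line.

The norm $G(z_1)\cdots G(z_k)$ is a rational function of $\tau$ with divisor $2\sum_j\bigl([f(a_j)]-[f(\infty)]\bigr)$, so it equals $Y(\tau)^2$ for some rational function $Y$. Hence $\Sigma=\Sigma^+\sqcup\Sigma^-$, where $y_1\cdots y_k=\pm Y(\tau)$ on $\Sigma^\pm$. Let $\sigma:C^k\to J$ be the Abel sum based at the Weierstrass point over $e_1$, and set
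$$Z(f)=\sigma_*([\Sigma^+]-[\Sigma^-])\in\CH^{g-1}(J).$$
This cycle is determined by $f$ up to sign.

\begin{theorem}\label{main}
Let $C$ be a very general hyperelliptic curve of odd genus $g=2k-3\geq 3$. Then admissible mappings exist, and for each of them the cycle $Z(f)_{(k-2)}$ is not algebraically equivalent to zero.
\end{theorem}

\begin{corollary}\label{cor}
For $C$ as in theorem \ref{main} the following holds.
\begin{enumerate}
\item $\Griff^p(J)\neq 0$ for $(g+1)/2\leq p\leq g-1$. If $g\geq 5$, each of these groups contains a nonzero class represented by a cycle with zero Abel--Jacobi invariant.
\item $\Griff^{n-1}(C^n)\neq 0$ for $n\geq (g+3)/2$.
\end{enumerate}
\end{corollary}

{\bf Remark.} Gluing $a_j$ to $b_j$ turns $\PP^1$ into a nodal curve of arithmetic genus $g+1$, and $f$ into a pencil on that curve. The curves $\Sigma^\pm/\mathfrak S_k$ are then the analogues of the special subvarieties of \cite{welters,special}. For $k=4$ this is a case of R.~Donagi's tetragonal construction \cite{donagi}. For $k=3$ it is the trigonal construction, applied to hyperelliptic curves as in \cite{smith}. It then leads to the Ceresa cycle of an isogenous Jacobian, and we claim no novelty for $g=3$.

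\subsection{An obstruction to algebraic equivalence}

\subsubsection{The class of a family of cycles}

Let $\cA\to S$ be a projective abelian scheme of relative dimension $g$ over a smooth variety. We denote its cohomology bundles by $\cH^i$, the Hodge filtration by $F^\bullet$ and the Gauss--Manin connection by $\nabla$. The linear mapping induced by $\nabla$ on the Hodge quotients will be denoted by $\bar\nabla$.

Let $\Delta\subset S$ be a polydisc. Filter the truncated holomorphic de Rham complex $\Omega^{\geq m}$ of $\cA_\Delta$ by the number of differentials that come from the base. This gives a spectral sequence with $E_1^{a,i}=\Gamma(\Delta,\Omega^a\otimes F^{m-a}\cH^i)$ and $d_1=\nabla$, see \cite{ko}. The endomorphism $[l]^*$ acts on the $i$-th row as $l^i$. So the higher differentials vanish, and the eigenspaces of $[l]^*$ give a decomposition
\begin{equation}\label{split}
\HH^n(\cA_\Delta,\Omega^{\geq m})=\bigoplus_i H^{n-i}\bigl(\Gamma(\Delta,\Omega^\bullet\otimes F^{m-\bullet}\cH^i)\bigr).
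\end{equation}
The same holds for forms with logarithmic poles over a coordinate hyperplane of $\Delta$. These decompositions are compatible with each other, with base change and with lowering $m$.

Fix an integer $k$ with $3\leq k\leq g$ and set
$$r=k-3,\qquad \cV=\cH^{2g-k},\qquad \cF=F^{g-k+1}\cV.$$
Poincar\'e duality identifies $\cF$ with the annihilator of $F^k\cH^k$. A cycle $Z$ of codimension $g-1$ on $\cA$ has a class in $\HH^{2g-2}(\cA_\Delta,\Omega^{\geq g-1})$. The component of this class with $i=2g-k$ is represented by a form
\begin{equation}\label{zeta}
\zeta\in\Gamma(\Delta,\Omega^{r+1}\otimes\cF),\qquad\nabla\zeta=0.
\end{equation}
We shall use the usual compatibility of cycle classes with rational equivalence, pullbacks, products and proper direct images.

\subsubsection{Folds}

Suppose now that $\cA$ is pulled back along a morphism $S\to B$ of smooth irreducible varieties, so that $\cV$ and $\cF$ are defined on $B$. Set
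$$N^j=(\Omega^j_B\otimes\cV)\big/\bigl(\Omega_B^j\otimes\cF+\Omega_B^{j-1}\wedge\nabla\cF\bigr),$$
and $N^j=0$ for $j<0$. These are coherent sheaves, and $N^\bullet$ is a module over $\Omega^\bullet_B$. The connection induces a differential $D:N^j\to N^{j+1}$ satisfying the Leibniz rule.

We say that $S\to B$ has a {\it fold} at $o\in S$ if in suitable local coordinates it is given by
$$(w,t_2,\ldots,t_d)\mapsto(t,t_2,\ldots,t_d),\qquad t=w^2.$$
Choose such coordinates and a form (\ref{zeta}) near $o$. The contraction of $\zeta$ with $\partial_w$ at $o$ is an $r$-form in $dt_2,\ldots,dt_d$ with values in $\cF$. Applying $\bar\nabla_{\partial_t}:\cF\to\cV/\cF$ to it, we get an element
$$\kappa\in N^r/(dt\wedge N^{r-1})$$
of the fibre at the image of $o$.

\begin{theorem}\label{obstruction}
Assume that near the image of $o$ the sheaves $N^0,\ldots,N^r$ are locally free, and that the sequence
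$$N^{r-2}\stackrel{dt\wedge}{\longrightarrow}N^{r-1}\stackrel{dt\wedge}{\longrightarrow}N^r$$
is exact on every fibre. If $Z_{(k-2)}$ is algebraically trivial on the geometric generic fibre of $\cA\to S$, then $\kappa=0$.
\end{theorem}

\subsubsection{The hyperelliptic family}\label{family}

We return to the case $g=2k-3$. Fix distinct complex numbers $e_1,e_2,e_3$, and let $B$ be the space of configurations $(e_1,\ldots,e_{2g+2})$ in $\C$ that extend them. It has dimension $2g-1$ and carries the family of curves $y^2=G(z)$ and the family of their Jacobians.

\begin{theorem}\label{exact}
For this family the sheaves $N^0,\ldots,N^r$ are locally free. For every nonzero cotangent vector $q$ of $B$ the sequence of fibres
$$0\longrightarrow N^0\stackrel{q\wedge}{\longrightarrow}N^1\stackrel{q\wedge}{\longrightarrow}\cdots\stackrel{q\wedge}{\longrightarrow}N^r$$
is exact.
\end{theorem}

Let $S_0$ be the variety of pairs formed by a point of $B$ and an admissible $f$, the latter taken up to automorphisms of the target. The simply branched $f$ form, up to these automorphisms, a smooth irreducible variety of dimension $2k-2$. Each of them has monodromy group $\mathfrak S_k$, so the ordered pairs of distinct points in its unramified fibres form a smooth irreducible curve. Choosing $2k-2$ such pairs and normalising $e_1,e_2,e_3$ by means of $\PGL_2(\C)$, we see that $S_0$ is smooth and irreducible of dimension $4k-7=\dim B$.

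The choice of one of the two halves of $\Sigma$ defines an \'etale double covering of $S_0$. Let $S$ be a connected component of it. The branch points of $\Sigma\to\PP^1$ stay distinct, so the curves $\Sigma^\pm$ form smooth families over $S$. The cycles $Z(f)$ are thus the fibres of a cycle $Z$ on the family of Jacobians over $S$.

\begin{theorem}\label{nonzero}
For a suitable choice of $e_1,e_2,e_3$ the mapping $S\to B$ has a fold at which, in suitable coordinates, $\kappa\neq 0$.
\end{theorem}

\subsection{Unsettled questions}

\subsubsection{Even genus}
Pairing off the branch points imposes $g+1$ conditions on a pencil of degree $k$, and such pencils depend on $2k-2$ parameters. These numbers can agree only if $g$ is odd. We do not know whether the Griffiths groups of a very general hyperelliptic Jacobian of even genus $g\geq 4$ vanish.

\subsubsection{The rank}
There are $(2g+1)!!$ ways to divide the branch points into pairs, and theorem \ref{main} applies to each of them. We have not determined the linear relations between the resulting classes.

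\section{Proof of theorem \ref{obstruction}}\label{proofobs}

Let $R\subset S$ be the component of the ramification divisor that passes through $o$. Near $o$ it is given by $w=0$. We begin, as in \cite{fakh,voisin}, by factoring an algebraically trivial cycle through a curve.

\begin{lemma}\label{primitive}
Suppose that $Z_{(k-2)}$ is algebraically trivial on the geometric generic fibre. Then near a general point of $R\cap\Delta$ we have $\zeta=\nabla\beta$, where $\beta$ is a section of $\Omega^r(\log R)\otimes\cF$.
\end{lemma}

{\bf Proof.} Over a finite extension of $\C(S)$ the cycle $Z_{(k-2)}$ is rationally equivalent to a sum of cycles $\Gamma_*\mathfrak d$. Here $\mathfrak d$ is a divisor of degree zero on a smooth projective geometrically connected curve, and $\Gamma$ is a cycle of codimension $g-1$ on the product of this curve and the generic fibre. All terms are treated in the same way, so we assume there is only one.

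Let $S'$ be the normalisation of $S$ in the extension, and let $R'\subset S'$ be an irreducible divisor dominating $R$. Take a regular projective model of the curve over the local ring of $R'$. The intersection form on the components of its special fibre is negative semidefinite, with kernel spanned by the whole fibre. So, after adding a vertical divisor with rational coefficients, we may assume that $\mathfrak d$ has degree zero on each component.

We spread these data out and replace $S'$ by an open subset meeting $R'$. We can then assume the following.
\begin{itemize}
\item $S'$ and $R'$ are smooth, and near each point of $R'$ the mapping $S'\to S$ is a cyclic covering branched along $R$ (possibly of degree 1).
\item The curve extends to a projective family $\cD\to S'$ with smooth total space, and $\mathfrak d$ has degree zero on every component of every fibre.
\item $\Gamma$ extends to the smooth variety $\cD\times_{S'}\cA_{S'}$, and $\Gamma_*\mathfrak d$ is rationally equivalent to $Z_{(k-2)}+W$, where $W$ is supported over $R'$.
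\end{itemize}

Take a point of $R'$. The cohomology class of $\mathfrak d$ vanishes on the fibre of $\cD$ over this point. By properness it vanishes in $H^2(\cD_{\Delta'},\C)=\HH^2(\cD_{\Delta'},\Omega^{\geq 0})$ for a small polydisc $\Delta'$ around the point. The class of $\Gamma$ belongs to $\HH^{2g-2}(\Omega^{\geq g-1})$, so the class of $\Gamma\cdot\mathfrak d$ becomes zero in $\HH^{2g}(\Omega^{\geq g-1})$. Taking the direct image, we find that the class of $\Gamma_*\mathfrak d$ becomes zero in $\HH^{2g-2}(\cA_{\Delta'},\Omega^{\geq g-2})$.

The class of $W$ comes from the Gysin mapping of the smooth divisor $\cA_{R'}$. By the residue sequence it vanishes once logarithmic poles along this divisor are allowed. Now we apply (\ref{split}) with logarithmic poles and $m=g-2$. It shows that the pullback of $\zeta$ equals $\nabla\beta'$, where $\beta'$ is a logarithmic $r$-form with values in $F^{g-2-r}\cV=\cF$. Averaging $\beta'$ over the group of the cyclic covering gives $\beta$. $\clubsuit$

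\medskip

Near a point of $R\cap\Delta$ we use a flat frame of $\cV$, in which $\nabla$ is the exterior derivative. The involution $w\mapsto -w$ acts on forms with values in $\cV$ and preserves $\cF$. We replace $\zeta$ and $\beta$ by their odd parts. This does not change the contraction of $\zeta$ with $\partial_w$ along $w=0$.

The odd meromorphic forms with poles on $w=0$ make up the complex $t^{1/2}\Omega_B^\bullet[t^{-1}]\otimes\cV$. This complex is exact, because the Lie derivative along $w\partial_w$ is invertible on it and homotopic to zero.

The contraction of $\zeta$ with $\partial_w$ is an even form $\xi=\xi_0+t\xi_1+\cdots$ with values in $\cF$, where the $\xi_n$ involve neither $w$ nor $dw$. Set
$$\nu=\int_0^w\xi\,dw=w\xi_0+\frac{w^3}{3}\xi_1+\cdots.$$
We have $\nabla\nu=\zeta$, since $\zeta$ is closed and its pullback to $w=0$ vanishes. Moreover, $\nu-w\xi=-\frac23w^3\xi_1+O(w^5)$, and along $t=0$ the image of $\xi_1$ modulo $\cF$ is $\bar\nabla_{\partial_t}\xi_0$. So the image of $\nu$ in $t^{1/2}N^r[t^{-1}]$ has the form
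\begin{equation}\label{lead}
\bar\nu=t^{3/2}\nu_0,\qquad \nu_0|_{t=0}=-\tfrac23\bar\nabla_{\partial_t}\xi_0,
\end{equation}
with $\nu_0$ a holomorphic section of $N^r$.

Let us work near a point given by lemma \ref{primitive}. The form $\nu-\beta$ is closed, hence exact, and $\beta$ maps to zero in $t^{1/2}N^r[t^{-1}]$. Therefore
$$\bar\nu=D(t^a\mu)=at^{a-1}dt\wedge\mu+t^aD\mu$$
for some $a\in\frac12+{\mathbb Z}$ and some holomorphic section $\mu$ of $N^{r-1}$.

Suppose that $a<5/2$. Then (\ref{lead}) shows that $dt\wedge\mu$ vanishes along $t=0$. By the exactness assumption, $\mu\equiv dt\wedge\lambda$ modulo $t$ for some section $\lambda$ of $N^{r-2}$. Subtracting $D(t^{a+1}\lambda)/(a+1)$ from $t^a\mu$ increases $a$ by 1 and does not change $\bar\nu$. After finitely many steps we have $a\geq 5/2$. Now (\ref{lead}) gives $\bar\nabla_{\partial_t}\xi_0\in dt\wedge N^{r-1}$ along $t=0$.

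The exactness assumption also implies that $dt\wedge:N^{r-1}\to N^r$ has constant rank. So $\bar\nabla_{\partial_t}\xi_0$ defines a holomorphic section of the vector bundle $N^r/(dt\wedge N^{r-1})$ over $t=0$. We have shown that it vanishes on a dense subset. Its value $\kappa$ at the origin is therefore zero. $\clubsuit$

\section{Proof of theorem \ref{exact}}\label{proofexact}

Fix a point of $B$. We identify $H^{1,0}(C)$ with $P_{g-1}$ by $p\mapsto p\,dz/y$, and $H^{0,1}(C)$ with the dual space. The cotangent space of $B$ is the space of quadratic differentials $h\,dz^2/G$, $h\in P_{2g-2}$. Explicitly, $h$ corresponds to $\sum_i\Res_{e_i}(h\,dz/G)\,de_i$. The derivative of the period mapping is dual to the multiplication of differentials. That is, up to a nonzero constant,
\begin{equation}\label{period}
\langle\bar\nabla_up,p'\rangle=\langle pp',u\rangle
\end{equation}
for $p,p'\in P_{g-1}$ and any tangent vector $u$.

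There is nothing to prove if $r=0$, so let $r>0$. Since $g-k=r$, we have $\cV/\cF=H^{r,g}(J)\cong\ext^rP_{g-1}$. The next Hodge quotient is $H^{r+1,g-1}(J)\cong P_{g-1}\otimes\ext^{r+1}P_{g-1}$. By (\ref{period}), the image $I\subset P_{2g-2}\otimes\ext^rP_{g-1}$ of $\bar\nabla$ is spanned by the elements
\begin{equation}\label{generators}
\sum_{i=0}^r(-1)^i\,pp_i\otimes p_0\wedge\cdots\wedge\widehat{p_i}\wedge\cdots\wedge p_r,\qquad p,p_0,\ldots,p_r\in P_{g-1}.
\end{equation}
The fibre of $N^j$ is the quotient of $\ext^jP_{2g-2}\otimes\ext^rP_{g-1}$ by $\ext^{j-1}P_{2g-2}\wedge I$. Its dimension does not depend on the point of $B$, so $N^j$ is locally free.

We compute these fibres using secant bundles on symmetric powers, as is done for syzygies of curves in \cite{el}. Let $\PP^m=\Sym^m\PP^1$. For $d\geq m$ there is an exact sequence
\begin{equation}\label{secant}
0\longrightarrow P_{d-m}\otimes\cO(-1)\longrightarrow P_d\otimes\cO\longrightarrow\cE_{m,d}\longrightarrow 0
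\end{equation}
on $\PP^m$. The fibre of $\cE_{m,d}$ at a divisor is the space of sections of $\cO_{\PP^1}(d)$ over that divisor. The sections of $\cO_{\PP^m}(n)$ are the symmetric polynomials in $x_1,\ldots,x_m$ of degree at most $n$ in each variable. Dividing $\det(p_i(x_j))$ by the Vandermonde determinant gives an isomorphism $\ext^mP_d\cong H^0(\cO(d-m+1))$. In particular,
$$\ext^rP_{g-1}\cong H^0(\PP^r,\cO(k)),\qquad \ext^{r+1}P_{g-1}\cong H^0(\PP^{r+1},\cO(k-1)).$$
Set $\cE=\cE_{r,2g-2}$, and let $M$ be the kernel of $P_{2g-2}\otimes\cO\to\cE$.

\begin{lemma}\label{image}
We have $I=H^0(\PP^r,M(k))$.
\end{lemma}

{\bf Proof.} The sections of $M(k)$ are the products of $\prod_{i=1}^r(z-x_i)$ and the sections of $\cO(g+k-2,k-1)$ on $\PP^1\times\PP^r$. Under this description, (\ref{generators}) corresponds up to sign to the product of $p(z)$ and the symmetric polynomial in $z,x_1,\ldots,x_r$ attached to $p_0\wedge\cdots\wedge p_r$.

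The direct image of $\cO(g+k-2,k-1)$ under the addition mapping $\PP^1\times\PP^r\to\PP^{r+1}$ is $\cE_{r+1,g-1}(k-1)$. So we have to show that
$$P_{g-1}\otimes H^0(\PP^{r+1},\cO(k-1))\longrightarrow H^0(\PP^{r+1},\cE_{r+1,g-1}(k-1))$$
is surjective. This follows from (\ref{secant}), as $H^1(\PP^{r+1},\cO(k-2))=0$. $\clubsuit$

\medskip

For $j\leq r$ the bundle $(\ext^j\cE)(k)$ has the standard left resolution with terms $\Sym^iM\otimes\ext^{j-i}P_{2g-2}\otimes\cO(k)$, $0\leq i\leq j$. These are sums of copies of $\cO(k-i)$ with $i<k$, so they have no higher cohomology. Together with lemma \ref{image}, this shows that $(\ext^j\cE)(k)$ has no higher cohomology and that its space of sections is the fibre of $N^j$.

A nonzero $q\in P_{2g-2}$ gives a section of the rank $r$ bundle $\cE$ on $\PP^r$. It has finitely many zeros, namely the divisors of degree $r$ contained in the divisor of $q\in H^0(\cO_{\PP^1}(2g-2))$. Hence the Koszul sequence
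$$0\longrightarrow\cO(k)\longrightarrow\cE(k)\longrightarrow\cdots\longrightarrow(\ext^r\cE)(k)$$
is exact. Its terms have no higher cohomology, and by induction from the left neither do the images of its arrows. So it remains exact on global sections. $\clubsuit$

\section{Proof of theorem \ref{nonzero}}

\subsection{Construction of a fold}

Take a simply branched $f$ of degree $k$ with simple poles. Let $U$ be the space of rational functions that have at most double poles at the poles of $f$ and no other poles. This is the space of first order deformations of $f$, and $\dim U=2k+1$. The deformations induced by automorphisms of the target form the subspace $U_0=\langle 1,f,f^2\rangle$.

\begin{Prop}\label{fold}
There are a function $\phi\in U\setminus U_0$ and pairs $(a_j,b_j)$, $1\leq j\leq 2k-2$, for which $f$ is admissible and the following holds.
\begin{enumerate}
\item The function $\phi$ separates the points of a general fibre of $f$.
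\item The common kernel of the functionals $\chi\mapsto\chi(a_j)-\chi(b_j)$ on $U$ is $U_0\oplus\C\phi$. They satisfy a single linear relation, and all its coefficients $c_j$ are nonzero.
\item The mapping $S\to B$ has a fold at the corresponding point $o$.
\end{enumerate}
\end{Prop}

{\bf Proof.} Let $T$ be the irreducible curve of unordered pairs $\{a,b\}$ of distinct points such that $f(a)=f(b)$ is finite and is not a critical value. The functionals $\chi\mapsto\chi(a)-\chi(b)$ define a mapping $T\to\PP((U/U_0)^*)=\PP^{2k-3}$. It is injective, since evaluations at four distinct points are independent on $U$. Its image lies in no hyperplane, since an element of $U$ that is constant on the fibres of $f$ belongs to $U_0$.

Take a general $\phi\in U$, and let $T_\phi$ be the finite set of $\{a,b\}\in T$ such that $\phi(a)=\phi(b)$. The general position theorem \cite[chapter III, \S 1]{acgh} states that any $n$ points of a general hyperplane section of an irreducible nondegenerate curve in $\PP^n$ are linearly independent. So any $2k-3$ elements of $T_\phi$ give independent functionals on $U$. Since $\phi$ is general, we also have the following.
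\begin{itemize}
\item The values $\lambda_1,\ldots,\lambda_k$ of $\phi/f^2$ at the poles of $f$ are distinct.
\item The function $\phi$ separates the points of each critical fibre of $f$, and $d\phi\neq 0$ at the critical points of $f$.
\item No fibre of $f$ contains two pairs from $T_\phi$. (For a given fibre this would impose two conditions on $\phi$.)
\item The function $\phi(a)-\phi(b)$ has simple zeros on $T$, by Bertini's theorem.
\end{itemize}
Thus $(f,\phi)$ maps $\PP^1\setminus f^{-1}(\infty)$ birationally onto a nodal curve in $\C^2$, whose nodes correspond to the elements of $T_\phi$. In particular, assertion 1 holds.

Let $\psi$ be a function that is regular away from the poles of $f$ and such that $\psi/f^3$ takes the values $\lambda_i^2$ at these poles. Set $U^+=U\oplus\C\psi$.

{\bf Claim.} If $\chi\in U^+$ satisfies $\chi(a)=\chi(b)$ for all $\{a,b\}\in T_\phi$, then $\chi\in U_0\oplus\C\phi$.

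Indeed, $\chi$ is a regular function on the nodal curve, so $\chi=\sum_{i<k}h_i(f)\phi^i$ for some polynomials $h_i$. Let $m=\max(\deg h_i+2i)$. The values of $\chi/f^m$ at the poles of $f$ are the values at $\lambda_1,\ldots,\lambda_k$ of a nonzero polynomial of degree less than $k$. They are not all zero, so $m\leq 3$. The values of $\chi/f^3$ are then given by a polynomial of degree at most 1 in $\lambda_i$. As $k\geq 3$, the coefficient of $\psi$ in $\chi$ must vanish. Hence $m\leq 2$, which proves the claim.

Since $\dim U^+=2k+2$, we can choose $2k-2$ pairs $\{a_j,b_j\}\in T_\phi$ whose functionals on $U^+$ already have common kernel $U_0\oplus\C\phi$. The mapping $f$ is admissible for these pairs. On $U$ the functionals have rank $2k-3$, and any $2k-3$ of them are independent. This proves assertion 2.

By assertion 2, the tangent space at $o$ to the fibre of $S\to B$ is spanned by $\phi$. Suppose that this tangent vector extends to second order inside the fibre. After a change of coordinate on the target, we get a deformation
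$$f_\varepsilon=\frac{Q+\varepsilon Q_1+\varepsilon^2Q_2}{L+\varepsilon L_1+\varepsilon^2L_2}\equiv f+\varepsilon\phi+\varepsilon^2\chi\pmod{\varepsilon^3}$$
with numerator and denominator of degree at most $k$ in $z$, and $\chi(a_j)=\chi(b_j)$ for all $j$. Expanding gives
$$\phi=\frac{Q_1L-QL_1}{L^2},\qquad \chi=\frac{Q_2L-QL_2}{L^2}-\phi\frac{L_1}{L}.$$
At the poles of $f$ we have $\phi/f^2=-L_1/Q$ and $\chi/f^3=(L_1/Q)^2$. So $\chi\in\psi+U$, contrary to the choice of the pairs.

The fibre therefore has length 2 at $o$. A finite mapping of degree 2 between smooth germs of the same dimension is a fold. $\clubsuit$

\medskip

Choose near $o$ a holomorphic family of functions representing the points of $S$. A tangent vector at $o$ then determines $\dot f\in U$ and the velocities of the branch points, subject to
\begin{equation}\label{tangent}
\dot f(a_j)+f'(a_j)\dot a_j=\dot f(b_j)+f'(b_j)\dot b_j.
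\end{equation}
Conversely, every solution with $\dot e_1=\dot e_2=\dot e_3=0$ comes from a tangent vector, after $\dot f$ is changed by an element of $U_0$.

It follows that $dt$ is proportional to $\sum_jc_j(f'(a_j)da_j-f'(b_j)db_j)$. This expression vanishes on the motions induced by the holomorphic vector fields $V\partial_z$ on $\PP^1$, because $Vf'\in U$. So it is given by a polynomial $q\in P_{2g-2}$ with
\begin{equation}\label{resq}
\Res_{a_j}\frac{q\,dz}{G}=c_jf'(a_j),\qquad\Res_{b_j}\frac{q\,dz}{G}=-c_jf'(b_j).
\end{equation}
These residues are nonzero, so $q$ is prime to $G$. We choose the coordinate $z$ so that $\infty$ is neither a zero nor a pole of the quadratic differential $q\,dz^2/G$. Then $\deg q=2g-2$. This also fixes $e_1,e_2,e_3$.

\subsection{A functional on $N^r$}

We shall evaluate $\kappa$ on the Schiffer variations at the zeros of $q$. To allow for multiple zeros, we extend scalars to the finite-dimensional algebra
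$$\A=\C[x_1,\ldots,x_r]/(q(x_1),\ldots,q(x_r)).$$
If $q$ has simple zeros, this amounts to trying all $r$-tuples of them.

Let $G_0=(z-e_1)(z-e_2)(z-e_3)$. For an element $x$ of a commutative $\C$-algebra such that $G(x)$ is invertible, set
$$V_x(z)=\frac{G_0(z)}{z-x},\qquad u_x=\sum_iV_x(e_i)\frac{\partial}{\partial e_i}.$$
The vector field $V_x\partial_z$ is regular at infinity, and $u_x$ is tangent to $B$. The residue theorem gives
\begin{equation}\label{schiffer}
\langle h,u_x\rangle=-h(x)G_0(x)/G(x),\qquad h\in P_{2g-2}.
\end{equation}
In particular, $u_{x_1},\ldots,u_{x_r}$ are annihilated by $dt$.

Take a general $x_0\in\C$. Then $u_{x_0}$ is transversal to $t=0$. By rescaling $t$ and adding multiples of $t$ to $t_2,\ldots,t_d$, we arrange that $\partial_t=u_{x_0}$ at the origin. Set
$$p_m=(z-x_0)^m\prod_{i=1}^r(z-x_i),\qquad\omega_m=p_m\frac{dz}{y},\qquad 0\leq m\leq k-1.$$
These differentials are holomorphic, since $r+k-1=g-1$. Let $\omega=\omega_0\wedge\cdots\wedge\omega_{k-1}\in H^{k,0}(J)\otimes\A$.

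By (\ref{period}) and (\ref{schiffer}), each $\omega_m$ is annihilated by $\bar\nabla_{u_{x_i}}$ for $i=1,\ldots,r$. Hence
\begin{equation}\label{functional}
\alpha\mapsto\langle\alpha(u_{x_1},\ldots,u_{x_r}),\omega\rangle
\end{equation}
is a well-defined linear mapping from the fibre of $N^r/(dt\wedge N^{r-1})$ to $\A$. We are going to show that it does not vanish on $\kappa$.

Lift the vector $u_x$ over $\C[x]/(q)$ to a vector in $T_oS\otimes\C[x]/(q)$. Let $\dot f$ be the corresponding variation of $f$, and set
$$\phi_x=\dot f+V_xf'.$$
Substituting $x_i$ for $x$, we get a lift $v_i$ of $u_{x_i}$ and functions $V_i$ and $\phi_i$, for $1\leq i\leq r$. Let $v_0=\partial_w$ and $V_0=0$, and let $\phi_0$ be the variation of $f$ along $v_0$. Modulo $U_0$, the function $\phi_0$ is a nonzero multiple of $\phi$.

Let $z_1^0,\ldots,z_{k-1}^0$ be the points other than $x_0$ in the fibre of $f$ through $x_0$. Since $r+2=k-1$, we can form the determinant
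$$\delta=\det\bigl(1,\phi_0(z_j^0),\ldots,\phi_r(z_j^0)\bigr)_{1\leq j\leq k-1}\in\A.$$

\begin{lemma}\label{residue}
The value of (\ref{functional}) on $\kappa$ is $\delta$ times a unit of $\A$.
\end{lemma}

{\bf Proof.} Let $\gamma\in H^1(C,\cO)=H^1(J,\cO)$ be the class of the principal parts of $y/(z-x_0)$ at the two points over $x_0$. Its pairing with $p\,dz/y$ is a nonzero multiple of $p(x_0)$. We have $p_m(x_0)=0$ for $m>0$, while $p_0(x_0)$ is a unit. So $\bar\nabla_{\partial_t}\omega$ is a unit times $\eta=\gamma\wedge\omega_1\wedge\cdots\wedge\omega_{k-1}$. Since Poincar\'e duality is flat, the value in question is a unit times
\begin{equation}\label{invariant}
\langle\zeta(v_0,\ldots,v_r),\eta\rangle.
\end{equation}

We first rewrite (\ref{invariant}) as an integral over $\Sigma$. Let $X$ be the fibre over $o$ of a smooth family $\mathcal X\to S$. Push out the conormal sequence of $X\subset\mathcal X$ along $(v_0,\ldots,v_r):T_o^*S\otimes\A\to\A^{r+1}$. We get an extension, functorial in $\mathcal X$,
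$$0\longrightarrow\bigoplus_{i=0}^r(\cO_X\otimes\A)\,ds_i\longrightarrow\widetilde\Omega_X\longrightarrow\Omega^1_X\otimes\A\longrightarrow 0.$$
As $\bar\nabla_{v_i}\omega_m=0$ for all $i$, the form $\omega_m$ lifts to a section of $\widetilde\Omega_J$. There is a unique lift $\tilde\omega_m$ on which every $[l]^*$ acts as $l$. Set
$$\tilde\eta=\gamma\wedge\tilde\omega_1\wedge\cdots\wedge\tilde\omega_{k-1}\in H^1(J,\ext^{k-1}\widetilde\Omega_J).$$

The class of $Z$ gives an element of $H^{g-1}(J,\ext^{g-1}\widetilde\Omega_J)$, and its product with $\tilde\eta$ lies in $H^g(J,\det\widetilde\Omega_J)=\A$. Since $[l]^*$ acts on $\tilde\eta$ as $l^k$, only the component with $i=2g-k$ in (\ref{split}) contributes. That component is the image of $\zeta(v_0,\ldots,v_r)\,ds_0\wedge\cdots\wedge ds_r$. So the product equals (\ref{invariant}) up to sign.

On the other hand, the class of a family of curves is Serre dual to the pullback of forms to the family. (This description is unaffected by the pushout, which does not change the conormal bundle of the curves.) So the product is also the difference of the traces of $\sigma^*\tilde\eta$ over $\Sigma^+$ and $\Sigma^-$, where
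$$\sigma^*\tilde\eta\in H^1(\Sigma,\det\widetilde\Omega_\Sigma)=H^1(\Sigma,\Omega^1_\Sigma)\otimes\A.$$

Next we compute $\sigma^*\tilde\omega_m$. The expression
\begin{equation}\label{lift}
\frac{p_m(z)}{y}\Bigl(dz-\sum_{i=0}^rV_i(z)\,ds_i\Bigr)
\end{equation}
is a regular section of $\widetilde\Omega_C$. Indeed, away from the zeros of $q$ the vector fields $v_i+V_i\partial_z$ are regular and tangent to the branch divisor. So they lift to the double covering, and (\ref{lift}) is the lift of $\omega_m$ that annihilates them. Near the zeros of $q$ the covering is unramified and the products $p_mV_i$ are regular.

On $C^k$ the form $\sigma^*\tilde\omega_m$ is the sum of the $k$ pullbacks of (\ref{lift}). This is because the difference is a constant combination of the $ds_i$ which is odd under the diagonal hyperelliptic involution. Now we differentiate the equations $f(z_j)=\tau$ of the family of curves $\Sigma$. At a general point of $\Sigma$ we obtain
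$$\sigma^*\tilde\omega_m=\sum_{j=1}^k\frac{p_m(z_j)}{y_jf'(z_j)}\Bigl(d\tau-\sum_{i=0}^r\phi_i(z_j)\,ds_i\Bigr).$$
By the Cauchy--Binet formula, the coefficient of $d\tau\wedge ds_0\wedge\cdots\wedge ds_r$ in $\sigma^*(\tilde\omega_1\wedge\cdots\wedge\tilde\omega_{k-1})$ is, up to a fixed sign,
\begin{equation}\label{binet}
\sum_{n=1}^k\frac{\det\bigl(p_1(z_j),\ldots,p_{k-1}(z_j)\bigr)_{j\neq n}\,\det\bigl(1,\phi_0(z_j),\ldots,\phi_r(z_j)\bigr)_{j\neq n}}{\prod_{j\neq n}y_jf'(z_j)}.
\end{equation}

The class $\sigma^*\gamma$ is the sum of the $k$ pullbacks of $\gamma$. So the traces are sums of residues at the $2^kk!$ points of $\Sigma$ over $\tau_0=f(x_0)$. At each of these points exactly one index $j$ satisfies $z_j=x_0$. The residue there is $y_jf'(x_0)$ times (\ref{binet}), and it is counted with the sign $y_1\cdots y_k/Y(\tau_0)$.

The contribution of the $n$-th term of (\ref{binet}) thus depends on $y_1,\ldots,y_k$ only through the factor $y_jy_n$. When we sum over the signs of $y_1,\ldots,y_k$, the terms with $n\neq j$ cancel. The term with $n=j$ is the same at all the points. The total is therefore
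$$\pm\frac{2^kk!\,G(x_0)f'(x_0)}{Y(\tau_0)\prod_jf'(z_j^0)}\,\det\bigl(p_m(z_j^0)\bigr)_{1\leq j,m\leq k-1}\cdot\delta.$$
The first determinant is the product of $\prod_jp_1(z_j^0)$ and a Vandermonde determinant. It is a unit of $\A$, since $q(z_j^0)\neq 0$ for general $x_0$. $\clubsuit$

\subsection{The determinant}

\begin{lemma}\label{det}
We have $\delta\neq 0$.
\end{lemma}

{\bf Proof.} Write $\phi_x=\sum_{n=0}^{2g-3}x^n\phi^{(n)}$. We view functions as vectors in $\C^{k-1}$ by evaluating them at $z_1^0,\ldots,z_{k-1}^0$. The coefficient of $x_1^{n_1}\cdots x_r^{n_r}$ in $\delta$ is $\det(1,\phi_0,\phi^{(n_1)},\ldots,\phi^{(n_r)})$. The elements of $U_0$ give multiples of the vector $1$, and the vectors $1$ and $\phi_0$ are independent by proposition \ref{fold}. So it suffices to show that the subspace $\Phi$ spanned by $1$, $\phi_0$ and the $\phi^{(n)}$ is the whole of $\C^{k-1}$.

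Over $\C[x]/(q)$ we have
$$\frac1{z-x}=\frac1{q(z)}\cdot\frac{q(z)-q(x)}{z-x}.$$
So the coefficients of $V_x$ span $G_0P_{2g-3}/q$. The corresponding vector fields are all those that vanish at $e_1,e_2,e_3$ and have poles bounded by the zeros of $q$. If $V\partial_z$ is such a field and $\dot f\in U$ solves (\ref{tangent}) for $\dot e_i=V(e_i)$, then $\dot f+Vf'\in\Phi$, because $\dot f$ is unique modulo $U_0\oplus\C\phi_0$.

For $1\leq j\leq 2k-2$ set
$$\rho_j=\frac1{z-a_j}-\frac1{z-b_j},\qquad W_j=\frac{G\rho_j}{q}.$$
The poles of the vector field $W_j\partial_z$ are bounded by the zeros of $q$. By (\ref{resq}), the function $W_jf'$ equals $1/c_j$ at both $a_j$ and $b_j$, and vanishes at the other branch points. Write $W_j=V+\widetilde V$, where $\widetilde V\in P_2$ and $V$ vanishes at $e_1,e_2,e_3$. Then $\dot f=\widetilde Vf'$ solves (\ref{tangent}) for $\dot e_i=V(e_i)$. Hence $W_jf'\in\Phi$.

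The function $Gf'/q$ is finite and nonzero at the points $z_i^0$. It remains to prove that the $\rho_j$ span $\C^{k-1}$. Suppose that $\sum_i\mu_i\rho_j(z_i^0)=0$ for all $j$. This means that the function
$$h(z)=\sum_{i=1}^{k-1}\frac{\mu_i}{z_i^0-z}$$
satisfies $h(a_j)=h(b_j)$ for all $j$. The functions $(f-\tau_0)h$ and $(f-\tau_0)^2h$ belong to $U$ and have the same property. By proposition \ref{fold} they lie in $U_0\oplus\C\phi$, so some nontrivial linear combination of them lies in $U_0$. Hence $h$ is a rational function of $f$. But the degree of $h$ is less than $k$, so $h$ is constant and all $\mu_i$ vanish. $\clubsuit$

\medskip

Proposition \ref{fold} and lemmas \ref{residue} and \ref{det} give theorem \ref{nonzero}.

\section{Proofs of theorem \ref{main} and corollary \ref{cor}}\label{proofmain}

By theorem \ref{nonzero}, the mapping $S\to B$ is dominant and generically finite. In particular, a general hyperelliptic curve of genus $g$ has admissible mappings. Theorem \ref{exact} shows that theorem \ref{obstruction} applies at the fold. Since $\kappa\neq 0$, the cycle $Z_{(k-2)}$ is not algebraically trivial on the geometric generic fibre over $S$.

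All our data are defined over a countable algebraically closed subfield of $\C$. A very general point of $B$ is generic over this field, and then so is every point of $S$ above it. Algebraic triviality is not affected by extensions of algebraically closed fields. So $Z_{(k-2)}$ is not algebraically trivial on the fibre over any such point. As $S$ maps onto $S_0$, this proves theorem \ref{main}. $\clubsuit$

\medskip

Let $s=k-2=(g-1)/2$, and let $\Theta$ be the class of a symmetric theta divisor on $J$. By K.~K\"unnemann's hard Lefschetz theorem \cite{kunnemann}, multiplication by $\Theta^{g+s-2p}$ is an isomorphism $\CH^p(J)_{(s)}\to\CH^{g+s-p}(J)_{(s)}$ whenever $2p-s\leq g$. Taking $p=k-1$, we can write $Z(f)_{(s)}=\Theta^r\cdot Z'$ with $Z'\in\CH^{k-1}(J)_{(s)}$.

Algebraically trivial cycles form an ideal, so none of the cycles $\Theta^i\cdot Z'\in\CH^{k-1+i}(J)_{(s)}$, $0\leq i\leq r$, is algebraically trivial. Their codimensions run from $(g+1)/2$ to $g-1$. The endomorphism $[l]^*$ acts on $H^{2p}(J,\Q)$ as $l^{2p}$ and on the $p$-th intermediate Jacobian as $l^{2p-1}$. So these cycles are homologically trivial, and their rational Abel--Jacobi invariants vanish if $s\geq 2$. This is the first assertion of corollary \ref{cor}.

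The image of $[\Sigma^+]-[\Sigma^-]$ in $C^k$ changes sign under the hyperelliptic involution of each factor. Its homology class therefore belongs to $H_2(C^k,\Q)\cap H_1(C,\Q)^{\otimes k}$, which is zero because $k\geq 3$. The cycle is not algebraically trivial, since its direct image $Z(f)$ is not. For $n>k$ we embed $C^k$ in $C^n$ as a section of the projection. This gives the second assertion. $\clubsuit$

\end{document}
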